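# BOUNDED BRAID GROUP ORBITS OF SL₂(ℂ) MONODROMY DATA AND THEIR CLOSURES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the bounded orbits of the pure braid group on the $SL_2(\mathbb C)$ character variety of a sphere with any number of punctures and arbitrary local monodromy. An infinite orbit is bounded if and only if the monodromy is unitary, or is real and supra-maximal in the sense of Deroin and Tholozan. If the monodromy is not dihedral, such an orbit is dense in a connected component of the real locus. Apart from the measures carried by finite orbits or by dihedral characters, the only ergodic invariant probability measures are the symplectic volumes of these components.

## INTRODUCTION

The subject of this paper is the action of the braid group $B_n$ on the tuples

$$M=(M_1,\dots,M_n),\qquad M_i\in SL_2(\mathbb C),\qquad M_1M_2\cdots M_n=\mathbf 1,$$

generated by the moves

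$$(M_i,M_{i+1})\mapsto(M_iM_{i+1}M_i^{-1},\,M_i).\tag{0.1}$$

A tuple is the same as a representation $\rho$ of the fundamental group $\pi$ of the sphere with $n$ punctures. The characters of these representations form an affine variety $\mathcal X$. By *the orbit* of $\rho$ we mean the orbit of its character under the pure braid group $P_n$. It is *bounded* if it is relatively compact in $\mathcal X$.

The action (0.1) describes the analytic continuation of the solutions of the Painlevé VI equation for $n=4$, and of the Garnier systems for $n\ge5$. Its finite orbits correspond to algebraic solutions (see [Cou]). They are now all known, by the work of Lisovyy and Tykhyy [LT], Tykhyy [Tyk], Lam, Landesman and Litt [LLL], and Bronstein and Maret [BM].

Less is known about the infinite bounded orbits. For $n=4$ and three unipotent entries, Dubrovin and Mazzocco [DM] exhibited a bounded invariant family, parameterized by positive definite Gram matrices. Cantat and Loray [CL] classified the bounded orbits for $n=4$ and arbitrary local monodromy. Cantat, Dupont and Martin-Baillon [CDM] classified the stationary measures in that case. For surfaces of positive genus the bounded orbits were found by Biswas, Gupta, Mj and Whang [BGMW]: apart from a dihedral family in genus one, they are unitary.

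The remaining surfaces are the spheres with $n\ge5$ punctures, for which, to our knowledge, the problem has stayed open. Here the answer has to be different, for two reasons. There are finite orbits with Zariski dense monodromy and non-real traces. Moreover, Deroin and Tholozan [DT] found compact invariant families of $SL_2(\mathbb R)$ characters for every $n$.

Let us recall these families. Identify $\mathbb{RP}^1$ with $\mathbb R/\mathbb Z$, and let $z$ be the translation $x\mapsto x+1$. A non-hyperbolic element $g\ne1$ of $PSL_2(\mathbb R)$ has a unique lift $\tilde g$ to $\mathbb R$ with $x\le\tilde g(x)\le x+1$ for all $x$. If all the $M_i$ are real, non-hyperbolic and different from $\pm\mathbf1$, then

$$\tilde M_1\cdots\tilde M_n=z^k,\qquad 1\le k\le n-1.\tag{0.2}$$

The integer $k$ is the *Euler number*. Reversing the orientation of the circle replaces it by $n-k$. We call $\rho$ *supra-maximal* if it is conjugate to such a tuple with $k=1$ or $k=n-1$. We call it *unitary* if it is conjugate into $SU(2)$, and *dihedral* if it preserves a pair of lines in $\mathbb C^2$.

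Reducible characters are fixed by $P_n$. An entry $\pm\mathbf 1$ can be deleted, after changing the sign of another entry if necessary. So, unless otherwise stated, **$\rho$ is irreducible and no $M_i$ equals $\pm\mathbf1$.**

In the first part of the paper we prove that the orbit is bounded if and only if it is finite, or $\rho$ is unitary, or $\rho$ is supra-maximal (Theorem 1.3). In Sections 1.1 and 1.2 we show that on an infinite bounded orbit all simple closed curves have traces in $[-2,2]$. In Section 1.3 we classify the representations with this property. The main tool is a maximum principle for the distance between the fixed points of two local monodromies.

In the second part we find the closures of the bounded orbits and the invariant measures (Theorems 2.2 and 2.3). The main step, in Section 2.2, starts from one curve whose trace varies along the orbit and produces a whole pants decomposition of such curves. In this part we leave aside the dihedral representations, for which (0.1) reduces to an affine action on tori.

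**Remark 0.1.** Several special cases and ingredients are known. Maret [Mar2] proved Theorem 1.2 when no simple closed curve, peripheral or not, has parabolic monodromy. Bouilly, Faraco and Maret [BFM] proved Theorem 2.2 for supra-maximal representations with elliptic local monodromy. Other results on orbit closures are due to Previte and Xia [PX] for $n=4$, and to Golsefidy and Tamam [GT] outside explicit exceptional sets. Ergodicity of the symplectic volume was proved by Goldman [Go2] in the unitary case and by Maret [Mar1] in the elliptic supra-maximal case. We do not use these results. We do use the theorem of Cantat and Loray for $n=4$, and the method of Goldman and Xia [GX] for passing from Dehn twists to twist flows.

## 1. THE BOUNDED ORBITS

### 1.1. Simple curves and Dehn twists

We first fix the terminology. Write $\pi=\langle\gamma_1,\dots,\gamma_n\mid\gamma_1\cdots\gamma_n=1\rangle$. A *basis* is any $n$-tuple obtained from $(\gamma_1,\dots,\gamma_n)$ by the moves (0.1) and their inverses. Its entries are called *generators*. Cut a basis into consecutive non-empty blocks and multiply the generators in each block. The resulting sequence $(g_1,\dots,g_m)$ is a *simple system*. It describes an embedded sphere with $m$ holes.

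We use the following standard facts.

**a)** The moves (0.1) and cyclic permutations carry simple systems to simple systems. By such moves, any subsequence can be brought to the front without changing its terms. Likewise, any generator of a block can be brought to the first or last place of the block, without changing that generator or the product of the block.

**b)** The terms of simple systems represent exactly the homotopically non-trivial simple closed curves, which we call *simple curves*. In particular, a product of some of the generators of a basis, taken in increasing order, is a simple curve or is trivial. The simple curves form finitely many $P_n$-orbits.

**c)** Every trace $\operatorname{tr}\rho(g)$ is a universal polynomial, with integer coefficients, in the traces of the increasing products of the $\gamma_i$ (see [Hor]).

Let $\mathcal T(\rho)$ be the set of traces of simple curves. It is the same at all points of the orbit. By b) and c), *the orbit is bounded (respectively finite) if and only if $\mathcal T(\rho)$ is bounded (respectively finite).*

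Let $\lambda_i^{\pm1}$ be the eigenvalues of $M_i$. Put

$$\Lambda=\Big\{\mu+\mu^{-1}:\ \mu=\prod_i\lambda_i^{\epsilon_i},\ \epsilon_i\in\{0,\pm1\}\Big\},\qquad \Omega=\{2\cos\pi q:\ q\in\mathbb Q\}.$$

The set $\Lambda$ is finite. The set $\mathcal T(\rho)\cap\Omega$ is finite too. Indeed, the traces lie in a finitely generated field, and the algebraic numbers in such a field have bounded degree.

A simple curve $c$ is the product of an initial block of some basis. We call the generators of this block *inner*, and the others *outer*. Their images generate the two *sides* of $c$. If one side is abelian, then $\operatorname{tr}\rho(c)\in\Lambda$.

The Dehn twist $T_c$ conjugates the inner side by $C=\rho(c)$ and fixes the outer side. We say that it *diverges* at $\rho$ if the characters of $T_c^j\rho$ tend to infinity as $j\to+\infty$ or as $j\to-\infty$. For $D=\operatorname{diag}(t,t^{-1})$ and $\zeta=t^2$ we have

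$$\operatorname{tr}(DAD^{-1}B)=A_{11}B_{11}+A_{22}B_{22}+\zeta A_{12}B_{21}+\zeta^{-1}A_{21}B_{12}.\tag{1.1}$$

**Lemma 1.1.** *Suppose that both sides of $c$ are non-abelian and that $C\ne\pm\mathbf1$.*

*i) If $C$ is diagonal, then (1.1) is a non-constant function of $\zeta$ for the images $A$, $B$ of some inner and some outer generator.*

*ii) If $\operatorname{tr}C\notin(-2,2)$, then $T_c$ diverges at $\rho$.*

Proof. i) Suppose that $A_{12}B_{21}=A_{21}B_{12}=0$ for all such $A$, $B$. Some $A$ is not diagonal, say $A_{12}\neq0$. Then every $B$ is upper triangular. Some $B$ is not diagonal, so every $A$ is upper triangular too. This contradicts irreducibility.

ii) If $\operatorname{tr}C\ne\pm2$, the eigenvalues of $C$ are not of modulus one, and the claim follows from i). Otherwise we may take $C=\pm\begin{pmatrix}1&1\\0&1\end{pmatrix}$, and then

$$\operatorname{tr}(C^jAC^{-j}B)=\operatorname{tr}AB+j\big[A_{21}(B_{11}-B_{22})-B_{21}(A_{11}-A_{22})\big]-j^2A_{21}B_{21}.$$

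Some generator is not upper triangular. Exchanging the sides if necessary, let $A_{21}\ne0$. If this polynomial were constant for every $B$, we would get $B_{21}=0$ and $B_{11}=B_{22}$ for every $B$. The outer side would then be abelian. QED

**Corollary 1.1.** *The orbit is bounded if and only if no Dehn twist diverges at $\rho$. In this case $\mathcal T(\rho)\subset[-2,2]\cup\Lambda$.*

### 1.2. The local monodromy of an infinite bounded orbit

We need the following result on four punctures.

**Theorem** ([CL], Theorems B and C, together with [BG]). *If $n=4$ and the orbit of a character is bounded and infinite, then $\operatorname{tr}M_i\in[-2,2]$ for $i=1,\dots,4$.*

Indeed, by [CL] such an orbit lies in a bounded component of the smooth real locus of the Fricke cubic, and the four traces are real. By [BG], such a component exists only when they belong to $[-2,2]$.

**Theorem 1.1.** *For any $n$, if the orbit of $\rho$ is bounded and infinite, then $\mathcal T(\rho)\subset[-2,2]$.*

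Proof. By Corollary 1.1 it is enough to show that $|\lambda_i|=1$ for all $i$.

Since $\mathcal T(\rho)$ is infinite, there is a simple curve $c$ whose trace is not in $\Lambda\cup\Omega$. Both its sides are non-abelian. We may take $C=\operatorname{diag}(\lambda,\lambda^{-1})$, where $|\lambda|=1$ and $\lambda$ is not a root of unity.

Let $A$ be the image of an increasing product of inner generators, and $B$ the image of an outer generator. The values of (1.1) at the points $\zeta=\lambda^{2j}$ belong to $\mathcal T(\rho)$. If (1.1) is not constant, it takes each value at most twice, so it is real at all but finitely many of these points. It is then real on the whole unit circle. Whether (1.1) is constant or not, we obtain

$$A_{12}B_{21}=\overline{A_{21}B_{12}}.\tag{1.2}$$

By Lemma 1.1 i) and (1.2), there are an inner and an outer generator whose images $A^0$, $B^0$ have non-zero off-diagonal entries. Conjugate $\rho$ by a diagonal matrix so that $|B^0_{12}|=|B^0_{21}|$. Then (1.2) gives

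$$|A_{12}|=|A_{21}|\tag{1.3}$$

for every increasing product $A$ of inner generators.

Let $N$ be the image of an inner generator. If $N=\operatorname{diag}(\mu,\mu^{-1})$, apply (1.3) to $A^0$ and to the increasing product of $N$ and $A^0$. This gives $|\mu|=1$.

If $N$ is not diagonal, consider the quadruple

$$\big(CN^{-1},\ N,\ B^0,\ (CB^0)^{-1}\big).$$

By a), it is the image of a simple system. The simple curves of this four-holed sphere are simple curves of the original surface, so the orbit of the quadruple is bounded. The orbit is infinite, because (1.1) is not constant for the pair $N$, $B^0$. The theorem quoted above gives $\operatorname{tr}N\in[-2,2]$.

The outer generators are treated by exchanging the two sides. QED

### 1.3. Real monodromy without hyperbolic simple curves

In this section we prove the following result.

**Theorem 1.2.** *One has $\mathcal T(\rho)\subset[-2,2]$ if and only if $\rho$ is unitary or supra-maximal.*

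**1.3.1. Rotation numbers.** We order the homeomorphisms of $\mathbb R$ pointwise. An element of $PSL_2(\mathbb R)$ is non-hyperbolic if and only if its lifts are comparable with every power of $z$.

For a non-hyperbolic $g\neq1$, let $\tau(g)\in[0,1]$ be the translation number of $\tilde g$. The values $0$ and $1$ correspond to the two classes of parabolic elements. Reversing the orientation replaces $\tau$ by $1-\tau$. We call $g$ *small* if $\tau(g)<1/2$.

The translation number is monotone. Comparing $\tilde g$ with $z\tilde h^{-1}$, we get

$$\tilde g\tilde h\ge z\ \Rightarrow\ \tau(g)+\tau(h)\ge1,\qquad\quad \tilde g\tilde h\le z\ \Rightarrow\ \tau(g)+\tau(h)\le1.\tag{1.4}$$

In particular,

$$g,h\text{ small and }gh\text{ non-hyperbolic}\quad\Rightarrow\quad gh\ne1\ \text{ and }\ \widetilde{gh}=\tilde g\tilde h.\tag{1.5}$$

For $g\in SL_2(\mathbb R)$ write $g=\frac12(\operatorname{tr}g)\mathbf 1+v_g$. The form $\langle v,w\rangle=-\frac12\operatorname{tr}vw$ on traceless matrices has signature $(1,2)$. We write $|v|^2=\langle v,v\rangle$. Then

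$$|v_g|^2=1-\tfrac14(\operatorname{tr}g)^2,\qquad \tfrac12\operatorname{tr}gh=\tfrac14\operatorname{tr}g\operatorname{tr}h-\langle v_g,v_h\rangle,$$

$$\operatorname{tr}(ghg^{-1}h^{-1})-2=4\big(\langle v_g,v_h\rangle^2-|v_g|^2|v_h|^2\big).\tag{1.6}$$

A non-hyperbolic $g\ne\pm\mathbf1$ has the form $\pm(\cos\pi\tau(g)\,\mathbf 1+v)$, where $v\neq0$ lies in the closed future cone and $|v|=\sin\pi\tau(g)$. For two such elements, $|\langle v_g,v_h\rangle|\ge|v_g||v_h|$. Equality holds if and only if they commute, that is, if and only if they have the same fixed point in the closed hyperbolic disc.

**1.3.2. A maximum principle.** The next lemma says that the local monodromies cannot turn in opposite directions too often.

**Lemma 1.2.** *Let $M$ be a real tuple with $\mathcal T(\rho)\subset[-2,2]$, and let $a$ be an entry with $\tau(a)\le1/2$. Then:*

*i) no other entry has $\tau=1-\tau(a)$;*

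*ii) at most one other entry has $1/2\le\tau\le1-\tau(a)$.*

Proof. Braids permute the conjugacy classes of the entries, so we may order these classes as we wish.

We first observe that *the first two entries cannot commute for all tuples of a $P_n$-orbit.* Suppose that they do, and call them $c$, $a$. Let $p$ be their common fixed point in the closed disc. Bring any other entry $g$ to the third place, twist about $ag$, and undo the first braid. The resulting pure braid fixes $c$ and conjugates $a$ by $ag$. Hence $ag$, and therefore $g$, fixes $p$. So all entries fix $p$, contrary to irreducibility.

Now let the tuple begin with $(c,a)$, where $1/2\le\tau(c)\le1-\tau(a)$. Put $\alpha=\pi\tau(a)$ and $\gamma=\pi(1-\tau(c))$, so that $0\le\alpha\le\gamma\le\pi/2$. Changing signs, we may assume that

$$\operatorname{tr}a=2\cos\alpha,\qquad \operatorname{tr}c=2\cos\gamma,$$

and that $v_a$ and $-v_c$ lie in the closed future cone. Then

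$$1\ \ge\ \tfrac12\operatorname{tr}ca=\cos\alpha\cos\gamma+|\langle v_a,v_c\rangle|.\tag{1.7}$$

If $\gamma=\alpha$, this forces $|\langle v_a,v_c\rangle|=|v_a||v_c|$. So $c$ and $a$ commute along the whole orbit, which is impossible. This proves i).

To prove ii), suppose that the tuple begins with $(c,a,d)$, where both $c$ and $d$ satisfy the inequalities of ii). By i), they are elliptic. For an elliptic $g$ put

$$u(g)=\frac{|\langle v_a,v_g\rangle|}{|v_g|}\ \ge\ \sin\alpha.$$

When $a$ is elliptic, $u(g)/\sin\alpha$ is the hyperbolic cosine of the distance between the fixed points of $a$ and $g$.

Let $S$ be the supremum of $\max\{u(c),u(d)\}$ over all tuples $(c,a,d,\dots)$ of the $P_n$-orbit. It is finite by (1.7), and $S>\sin\alpha$ by the first observation. Put $\varepsilon=(S-\sin\alpha)/2$.

Take a tuple of the orbit for which the maximum is at least $S-\varepsilon$. Suppose that the maximum is $u(c)$; the other case is symmetric, with $ad$ in place of $ca$. Put $h=ca$. It does not commute with $a$. The $j$-th power of the twist about $h$ replaces $a$ by $h^jah^{-j}$ and fixes $d$. Hence

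$$|\langle h^jv_ah^{-j},v_d\rangle|\le S\,|v_d|\qquad\text{for all }j.\tag{1.8}$$

If $h$ were parabolic, the scalar product in (1.8) would be a quadratic polynomial in $j$. Its leading coefficient would be a non-zero multiple of $\langle v_a,v_h\rangle\langle v_h,v_d\rangle\ne0$, contradicting (1.8).

So $h$ is elliptic, and it acts as a non-trivial rotation about a future unit vector $X$. The averages of the vectors $h^jv_ah^{-j}$ converge to $\langle v_a,X\rangle X=u(h)X$. Since $|\langle X,v_d\rangle|\ge|v_d|$, inequality (1.8) gives

$$u(h)\le S.\tag{1.9}$$

On the other hand, by (1.7),

$$\tfrac12\operatorname{tr}h=\cos(\gamma-\alpha)+(u(c)-\sin\alpha)\sin\gamma\ \ge\ \cos\gamma+\varepsilon\sin\gamma.$$

Therefore $|v_h|^2\le(1-\varepsilon^2)|v_c|^2$. The commutators of $a$ with $c$ and with $h$ have the same trace, so (1.6) gives

$$\big(u(c)^2-\sin^2\alpha\big)|v_c|^2=\big(u(h)^2-\sin^2\alpha\big)|v_h|^2.$$

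Together with (1.9), this yields

$$u(c)^2-\sin^2\alpha\le(1-\varepsilon^2)(S^2-\sin^2\alpha).$$

Letting the maximum tend to $S$, we obtain a contradiction. QED

**1.3.3. Proof of Theorem 1.2.** Unitary matrices have traces in $[-2,2]$. For supra-maximal tuples the inclusion $\mathcal T(\rho)\subset[-2,2]$ is due to [DT], and the proof is short. We may assume $k=1$. The moves (0.1) preserve $k$. Every initial product of the lifts lies between the identity and $z$, so it is not hyperbolic.

Conversely, let $\mathcal T(\rho)\subset[-2,2]$. By c) the character is real. An irreducible representation with real character is conjugate into $SU(2)$ or into $SL_2(\mathbb R)$ (see [MS], Proposition III.1.1). In the second case we prove $k\in\{1,n-1\}$ by induction on $n$. For $n=3$ this is contained in (0.2).

Let $n\ge4$. Choose an entry $a$ for which $\min\{\tau,1-\tau\}$ is least, and choose the orientation so that $\tau(a)\le1/2$. By Lemma 1.2 i), every other entry satisfies

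$$\tau(a)\le\tau<1-\tau(a).$$

In particular, $a$ is small. By Lemma 1.2 ii), all entries except at most one are small. We claim that $k=1$.

For $n=4$, arrange the tuple as $(a,b,c,d)$ with $b$ and $c$ small. By (1.5), $\tilde b\tilde c\le z$, so $\tilde a\tilde d\ge z^{k-1}$. Since $\tau(a)+\tau(d)<1$, the first implication in (1.4) gives $k=1$.

For $n\ge5$, bring two non-commuting entries to the front. At least two of the remaining entries are small. Make them adjacent, without touching the first two, and replace them by their product.

By (1.5), the new tuple has $n-1$ entries different from $\pm\mathbf 1$, and it has the same Euler number $k$. It is irreducible, because its first two entries have no common fixed point in the closed disc. Its simple curves are non-hyperbolic. By induction, $k=1$ or $k=n-2$.

The new tuple has at least $n-3\ge2$ small entries. If $k=n-2$, reversing the orientation gives a tuple with Euler number $1$ and two entries with $\tau>1/2$. The product of their lifts is at most $z$, which contradicts (1.4). Hence $k=1$. QED

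### 1.4. The list of the bounded orbits

Corollary 1.1 and Theorems 1.1 and 1.2 give the main result of this part.

**Theorem 1.3.** *The following conditions are equivalent:*

*i) the orbit of $\rho$ is bounded;*

*ii) no Dehn twist diverges at $\rho$;*

*iii) the orbit is finite, or $\rho$ is unitary, or $\rho$ is supra-maximal.*

**Remark 1.1.** The finite orbits must be listed separately, for every $n$. For example, take a tuple with two antidiagonal entries and arbitrary diagonal entries in the other places. Every simple curve has trace zero or has an abelian side. So the orbit is finite, although the local eigenvalues need not have modulus one.

Theorem 1.2 also gives an arithmetic test for finiteness. The argument by Galois conjugation appears, for three unipotent entries, in [DM], Section 1.4.2, where it is attributed to Vinberg.

**Corollary 1.2.** *Suppose that all the $\lambda_i$ are roots of unity. The orbit is finite if and only if the traces of $\rho$ are algebraic integers and every Galois conjugate of its character is unitary or supra-maximal.*

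Proof. If the orbit is finite, Lemma 1.1 shows that a curve with non-abelian sides has monodromy of finite order. Since $\Lambda\subset\Omega$, we get $\mathcal T(\rho)\subset\Omega$. The traces are algebraic integers by c), and Theorem 1.2 applies to every conjugate. Conversely, a number field contains only finitely many integers with all conjugates in $[-2,2]$. QED

## 2. CLOSURES OF THE BOUNDED ORBITS AND INVARIANT MEASURES

### 2.1. Twist flows

Fix the non-central conjugacy classes of $M_1,\dots,M_n$. The characters of the irreducible tuples with entries in these classes form a smooth locally closed subvariety $\mathcal M\subset\mathcal X$, of pure dimension $2n-6$. It carries a $P_n$-invariant symplectic form (see [GHJW]). The real characters form a real symplectic manifold $\mathcal M_{\mathbb R}$.

From now on we write $g$ for $\rho(g)$ when there is no risk of confusion. The *flow of a simple curve* $c$ conjugates the inner side of $c$ by $\exp s(c-c^{-1})$ and fixes the outer side. By a theorem of Goldman [Go1] (see also [GX]), it is the Hamiltonian flow of $\operatorname{tr}c$, up to a constant factor. For real $s$ it preserves $\mathcal M_{\mathbb R}$ and its symplectic volume.

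If $\operatorname{tr}c\in[-2,2]$ at a point, then $T_c$ moves this point along its real flow line. If moreover $\operatorname{tr}c\notin\Omega$, the flow line is periodic and $T_c$ acts on it as an irrational rotation.

### 2.2. The Zariski closure of the orbit

**Theorem 2.1.** *Suppose that $\rho$ is not dihedral and that its orbit is bounded and infinite. Then the Zariski closure of the orbit in $\mathcal M$ has dimension $2n-6$.*

Let $V$ be an irreducible component of this closure. The group permutes the components transitively, so $\dim V>0$. The points of the orbit lying in $V$ are Zariski dense in $V$; we call them *orbit points*. A simple curve is *active* if its trace is not constant on $V$.

By Theorem 1.3, the monodromy at an orbit point is conjugate into $SU(2)$ or $SU(1,1)$, and the traces of simple curves lie in $[-2,2]$. In both groups an elliptic element can be diagonalized, and the two off-diagonal entries of any element have equal moduli. This gives the following property.

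**(R)** *At an orbit point, let $c$ be a simple curve with $\operatorname{tr}c\ne\pm2$. If $g$ does not commute with $c$, then the pair $(g,c)$ is irreducible.*

We recall that, for $\operatorname{tr}c\neq\pm2$, the pair $(g,c)$ is irreducible exactly when both off-diagonal entries of $g$ in an eigenbasis of $c$ are non-zero.

**Lemma 2.1.** *The flow of an active curve $c$ preserves $V$. If a simple curve $d$ is not active, then the derivative of $\operatorname{tr}c$ along the flow of $d$ vanishes on $V$.*

Proof. Some power $T_c^N$ preserves $V$. The orbit points with $\operatorname{tr}c\notin\Omega$ are Zariski dense in $V$, since $\mathcal T(\rho)\cap\Omega$ is finite. At such a point the $T_c^N$-orbit is Zariski dense in the complex flow line. Hence the vector field of the flow is tangent to $V$.

It follows that the Poisson bracket $\{\operatorname{tr}c,\operatorname{tr}d\}$ vanishes on $V$. The second claim follows from the skew-symmetry of the bracket. QED

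**Definition.** A simple system $(g_1,g_2,g_3,g_4)$ is *good* if $x=g_1g_2$ is active and the pairs $(g_1,g_2)$ and $(g_3,g_4)$ are irreducible at a general point of $V$.

For a good system put $y=g_2g_3$. By (1.1), $\operatorname{tr}y$ is not constant along a general flow line of $x$. Therefore

$$y\text{ is active},\qquad\{\operatorname{tr}x,\operatorname{tr}y\}\not\equiv0\ \text{ on }V.\tag{2.1}$$

**Lemma 2.2.** *Let $(g_1,g_2,g_3,g_4)$ be good, and suppose that the four traces $\operatorname{tr}g_i$ do not all vanish identically on $V$. Then every $g_i$ whose block contains at least two generators is active.*

Proof. By a), it is enough to treat $g_1$. Suppose that it is not active.

We work at a general point of $V$, in an eigenbasis of $x$. The off-diagonal entries of $g_1$ and $g_3$ are non-zero. We realize the flow of $x$ by conjugating the blocks of $g_3$ and $g_4$ by diagonal matrices, keeping the other two blocks fixed. There are two cases.

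*Case 1: the generators in the block of $g_1$ commute on $V$.* Let $a$, $b$ be the last two of them. They are non-central and commute with $g_1$, so their traceless parts are non-zero multiples of that of $g_1$.

The curve $w=bg_3$ is simple. By (1.1), its trace varies along the flow of $x$, while $\operatorname{tr}b$ and $\operatorname{tr}g_3$ stay fixed. Hence $w$ is active. Moreover, at a general point, $\operatorname{tr}w\ne\pm2$ and the pair $(b,g_3)$ is irreducible.

In an eigenbasis of $w$, both $b$ and $a$ therefore have non-zero off-diagonal entries. The flow of $w$ conjugates $b$ and fixes $a$, so by (1.1) it changes $\operatorname{tr}ab$. This flow preserves $V$. But $a$ and $b$ commute on $V$, so $\operatorname{tr}ab$ takes at most two values there. This is a contradiction.

*Case 2: they do not all commute.* The centralizer of $g_1$ is abelian, so some generator of the block does not commute with $g_1$. Thus we can write $g_1=ab$, where $(a,b,g_2,g_3,g_4)$ is a simple system and neither $a$ nor $b$ commutes with $g_1$. The matrices $a$, $b$ are not both diagonal. Replacing $(a,b)$ by $(aba^{-1},a)$ if necessary, we may assume that $b$ is not diagonal.

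By (1.1), the simple curve $bg_3$ is active. By Lemma 2.1, the derivative of its trace along the flow of $g_1$ vanishes on $V$. This means that

$$\operatorname{tr}(Qg_3)=0,\qquad Q=g_1b-bg_1\ne0.$$

This equation holds along the whole flow line of $x$, on which $Q$ is fixed. By (1.1), the traceless matrix $Q$ is diagonal, and the two diagonal entries of $g_3$ are equal. Since $\operatorname{tr}(Qg_1)=0$, the two diagonal entries of $g_1$ are equal as well.

Now $g_2=g_1^{-1}x$ and $g_4^{-1}=xg_3$. We obtain the identities

$$2\operatorname{tr}g_2=\operatorname{tr}g_1\operatorname{tr}x,\qquad 2\operatorname{tr}g_4=\operatorname{tr}g_3\operatorname{tr}x\qquad\text{on }V.$$

The flow of $y$ preserves $V$ and the four traces $\operatorname{tr}g_i$. By (2.1), it does not preserve $\operatorname{tr}x$. Hence all four traces vanish on $V$, contrary to the assumption. QED

**Proof of Theorem 2.1.** We first find one system to which Lemma 2.2 applies.

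Since $\dim V>0$, there is an active curve $x$, by c). Take an orbit point at which $\operatorname{tr}x\notin\Lambda\cup\{\pm2\}$, and diagonalize $x$. Both sides are non-abelian, so each has a non-diagonal generator. Since $\rho$ is not dihedral, some generator is neither diagonal nor antidiagonal.

We can therefore choose a non-diagonal inner generator $g_2$ and a non-diagonal outer generator $g_3$ which are not both antidiagonal. Complete them to a simple system $(g_1,g_2,g_3,g_4)$ with $g_1g_2=x$. It is good, by (R). A matrix $g$ with $\operatorname{tr}g=\operatorname{tr}xg=0$ is antidiagonal. Applying this to $g_2^{-1}$ and $g_3$, we see that the four traces do not all vanish.

By Lemma 2.2, we now have a subsurface $\Sigma$, decomposed into at least two pairs of pants, with the following properties:

1) the monodromy of each pair of pants is irreducible at a general point of $V$;

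2) the curves of the decomposition, and the non-peripheral boundary curves of $\Sigma$, are active.

Suppose that $\Sigma$ has a non-peripheral boundary curve $g$. At an orbit point with $\operatorname{tr}g\notin\Lambda\cup\{\pm2\}$, the side of $g$ away from $\Sigma$ is non-abelian. Some generator of this side does not commute with $g$. By (R), this generator and $g$ are two boundary curves of a new pair of pants with irreducible monodromy.

The new pair of pants and its neighbour in $\Sigma$ form a good system. One of its four boundary curves is a curve of the decomposition of $\Sigma$, so its trace is not identically zero. By Lemma 2.2, the enlarged subsurface again has properties 1) and 2).

After finitely many steps we obtain a pants decomposition $x_1,\dots,x_{n-3}$ of the whole surface. Each $x_i$ is the middle curve of a good system. Let $y_i$ be the corresponding curve in (2.1). It is disjoint from the $x_j$ with $j\ne i$. At a general point of $V$ we have

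$$\{\operatorname{tr}x_i,\operatorname{tr}x_j\}=0,\qquad\{\operatorname{tr}x_i,\operatorname{tr}y_j\}\ne0\iff i=j.$$

Hence the $2n-6$ Hamiltonian fields of these curves are linearly independent. They are tangent to $V$ by Lemma 2.1. QED

### 2.3. Density and invariant measures

**Theorem 2.2.** *Suppose that $\rho$ is not dihedral and that its orbit is bounded and infinite. Let $\mathcal K$ be the connected component of $\mathcal M_{\mathbb R}$ containing the character of $\rho$. Then the orbit is a dense subset of $\mathcal K$.*

Proof. At the points of the orbit, every Dehn twist acts along a real flow line. The twists generate the action of $P_n$, so the orbit lies in $\mathcal K$.

Let $\mathcal M_0$ be the connected component of $\mathcal M$ containing $\mathcal K$. It is irreducible, because $\mathcal M$ is smooth. By Theorem 2.1, the orbit is Zariski dense in $\mathcal M_0$.

By c), there are simple curves $c_1,\dots,c_m$ whose traces embed $\mathcal M_0$ in $\mathbb C^m$. We discard those with constant trace. The Hamiltonian fields of the remaining ones span every tangent space of $\mathcal K$. So the group generated by their real flows has open orbits, and it is transitive on $\mathcal K$.

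By Zariski density, we can choose a point $p$ of the orbit at which no $\operatorname{tr}c_j$ belongs to $\Omega$. Let $\phi_j^s$ be the flow of $c_j$. We prove by induction on $l$ that all the points

$$\Phi(s_1,\dots,s_l)=\phi_{j_l}^{s_l}\circ\cdots\circ\phi_{j_1}^{s_1}(p),\qquad s\in\mathbb R^l,$$

lie in the closure of the orbit.

Assume this for $\Phi$, and fix $j$. The function $\operatorname{tr}c_j\circ\Phi$ is real analytic and takes values in $[-2,2]$. Its value at $0$ is not in the countable set $\Omega$. By Baire's theorem, its value is outside $\Omega$ for a dense set of $s$.

For such $s$, the $T_{c_j}$-orbit of $\Phi(s)$ is dense in the flow line of $c_j$ through $\Phi(s)$. This flow line therefore lies in the closure of the orbit of $\rho$. By continuity the same holds for all $s$, which completes the induction. QED

In the last theorem we drop the standing assumption on $\rho$.

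**Theorem 2.3.** *Let $\nu$ be an ergodic $P_n$-invariant Borel probability measure on $\mathcal X$. Suppose that $\nu$ is carried neither by a finite orbit nor by the dihedral characters. Then, after deleting the central entries, $\nu$ is the normalized symplectic volume of a connected component $\mathcal K$ of some $\mathcal M_{\mathbb R}$, consisting of unitary or supra-maximal characters.*

Proof. By ergodicity, almost every character has an infinite orbit, hence is irreducible, and is not dihedral. The conjugacy classes of the entries are almost surely constant. So we may regard $\nu$ as a measure on some $\mathcal M$.

By the Poincaré recurrence theorem, at almost every point no Dehn twist diverges. By Corollary 1.1, almost every orbit is bounded. By Theorem 2.2 and ergodicity, $\nu$ is carried by a single component $\mathcal K$, in which almost every orbit is dense. By Theorems 1.1 and 1.2, all points of $\mathcal K$ are unitary or supra-maximal. We keep the notation $\mathcal M_0$, $c_j$, $\phi_j^s$ of the previous proof.

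Every proper subvariety of $\mathcal M_0$ has measure zero. Otherwise, choose an irreducible one of positive measure and least dimension. Its distinct translates have equal measures and meet in null sets, so they are finite in number. Their union is a proper invariant subvariety of positive measure. This contradicts Theorem 2.1.

In particular, $\operatorname{tr}c_j\notin\Omega$ almost everywhere. Let $f$ be a bounded continuous function on $\mathcal K$. Its averages under the powers of $T_{c_j}$ converge almost everywhere to its mean $\bar f$ over the flow line of $c_j$. Hence $\int f\,d\nu=\int\bar f\,d\nu$. The function $f\circ\phi_j^s$ has the same mean as $f$, so $\nu$ is invariant under $\phi_j^s$.

Write $\nu$ as a distribution times the symplectic volume. The flows preserve the volume, so their vector fields annihilate this distribution. These fields span every tangent space, and $\mathcal K$ is connected. Therefore the distribution is constant. QED

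### 2.4. The complete list

We collect the results on orbits in one statement.

**Classification Theorem.** *Let $n\geq4$, and let $M$ be an irreducible tuple in $SL_2(\mathbb C)$ with product $\mathbf 1$ and no entry equal to $\pm\mathbf1$. Exactly one of the following holds.*

1. *The orbit is finite.*
2. *The orbit is infinite and bounded, and $M$ is unitary or supra-maximal. If $M$ is not dihedral, the orbit is dense in a connected component of $\mathcal M_{\mathbb R}$, of real dimension $2n-6$.*
3. *The character of $M$ tends to infinity under the positive or the negative powers of a single Dehn twist.*
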